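# Adaptive DPG methods driven by their built-in estimator converge linearly and are instance optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the primal discontinuous Petrov–Galerkin (DPG) method for second-order elliptic problems, in any dimension and with any polynomial degree. The adaptive loop uses the built-in residual estimator, Dörfler marking, and one bisection per marked element. We prove that it converges linearly for every bulk parameter and every right-hand side in $L^2$. For small bulk parameters it is instance optimal: up to constants, each computed mesh is as good as the best mesh of its size. The same holds for the natural adaptive least-squares method with piecewise polynomial data. The argument also shows that the standard adaptive Galerkin method for the Poisson problem is instance optimal in every dimension, both with Dörfler marking and with maximum marking.

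## 1. Introduction

Führer, Heuer and Karkulik [FHK] analyse backward Euler time stepping with the primal DPG method of [DG], on a fixed mesh and for smooth solutions. A main reason for using DPG instead of a Galerkin method is that it supplies its own error indicators, the local norms of the minimised residual. These are routinely used to refine the mesh when the solution is not smooth. We ask whether this procedure converges linearly and whether it produces optimal meshes.

**Best previous results.**

- *DPG.* The built-in estimator, together with an oscillation term, is reliable and efficient [CDG]. Carstensen and Hellwig [CH] proved optimal rates for lowest-order DPG schemes, but they replace the built-in estimator by a different one. I know of no linear convergence or optimality theorem for the built-in DPG estimator for elliptic problems.
- *Least squares.* Optimal rates are known with alternative estimators [CP]. With the built-in estimator, convergence without a rate is known [FP, GS]. Linear convergence is known for a lowest-order method with bulk parameter close to one [CPB]. Dahmen [Da] recently obtained linear convergence and optimal rates for an abstract class of $L^2$ least-squares methods. His analysis needs no small bulk parameter and rests on a "data-visibility" condition tied to the refined region. It concerns mesh-independent $L^2$ residuals, which the DPG residual is not.
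- *Galerkin.* Rate optimality is classical [BDD, S07, CKNS]. It was recently extended to every bulk parameter below one [DS] and to maximum marking [Li]. For a loop without coarsening, the stronger property of instance optimality was known only in two dimensions and for a modified maximum strategy [DKS, IP].

**What is new.** Theorem 1 gives linear convergence and instance optimality for DPG with its built-in estimator. Theorem 2 does the same for least squares. Theorem 3 upgrades the rate optimality results of [DS, Li] to instance optimality in all dimensions.

There are three obstacles.

1. The built-in indicators contain no mesh-size factor, and an indicator may be large because of errors committed elsewhere. We replace the usual estimator reduction by a sparse approximation property of dual solutions (Sections 4 and 6).
2. The DPG residuals on nested meshes satisfy no Pythagoras identity. We show that DPG is nevertheless a stable Galerkin method on nested spaces for one fixed saddle-point form (Section 7).
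3. The usual optimality proof charges the whole cost of a competitor mesh to every step. We charge each of its bisections only a bounded number of times (Section 5).

## 2. Setting and results

### Meshes and notation

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz polytope. Let $T_0$ be a conforming simplicial mesh satisfying the matching condition of [S08], and let $\mathbb T$ be the set of its conforming newest-vertex-bisection refinements. We write $T\le T'$ if $T'$ refines $T$. In that case the *depth* of $K\in T'$ over $T$ is the number of bisections separating $K$ from its ancestor in $T$.

We use the following standard facts [BDD, S08, CKNS]. The family $\mathbb T$ is uniformly shape regular. It contains the uniform refinements of $T_0$ and the overlay $T\oplus T'$ of any two members. If $T_{j+1}$ is the coarsest conforming refinement of $T_j$ in which all elements of $M_j\subset T_j$ are bisected, then
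$$\#T_\ell-\#T_0\lesssim\sum_{j<\ell}\#M_j.\tag{1}$$
This also holds with any fixed number of bisection generations per marked element.

We put $h_K=|K|^{1/d}$, and write $\|\cdot\|_K$ and $\|\cdot\|_{1,K}$ for the $L^2$ and $H^1$ norms. Derivatives of broken functions are taken elementwise. The operator $\Pi^m$ is the $L^2$ projection onto the space $P^m(T)$ of piecewise polynomials of degree at most $m$, with $\Pi^{-1}=0$.

For a nonnegative function $a$ on simplices, put $a(\mathcal S)=(\sum_{K\in\mathcal S}a(K)^2)^{1/2}$. Let $\omega_K$ be the set of elements touching $K$, and let $\mathcal S^+$ be $\mathcal S$ enlarged by two layers of touching elements. Then $\#\mathcal S^+\lesssim\#\mathcal S$. By Cauchy–Schwarz, for every $\mathcal S\subset T$,
$$\sum_{K\in T}a(\omega_K)\,a'(\omega_K)\lesssim a(T)\,a'(\mathcal S^+)+a(T\setminus\mathcal S)\,a'(T).\tag{2}$$

Hidden constants may depend on $T_0$, the coefficients, the polynomial degrees and the parameters of the method. They never depend on the right-hand side or on the current mesh.

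### The adaptive loop

Given indicators $\eta_T(K)$, write $\eta_T=\eta_T(T)$ and $\eta_\ell=\eta_{T_\ell}$. Fix $\theta\in(0,1]$. For $\ell=0,1,\dots$:

1. Solve on $T_\ell$ and sort the elements by decreasing indicator.
2. Let $M_\ell$ be the shortest initial segment with $\eta_\ell(M_\ell)\ge\theta\eta_\ell$.
3. Let $T_{\ell+1}\in\mathbb T$ be the coarsest refinement of $T_\ell$ in which all elements of $M_\ell$ are bisected.

The loop *converges linearly* if there are $C$ and $q<1$ with
$$\eta_{\ell+n}\le Cq^n\eta_\ell\qquad(\ell,n\ge0).\tag{LC}$$
It is *instance optimal* if there is $C$ such that, for all $\ell$,
$$\eta_\ell\le C\eta_T\quad\text{for every }T\in\mathbb T\text{ with }\#T-\#T_0\le C^{-1}(\#T_\ell-\#T_0).\tag{IO}$$
Property (IO) needs no regularity of the solution. It implies that the loop attains every algebraic rate attainable in $\mathbb T$.

### The problem and the DPG method

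Let $A$ be symmetric positive definite and constant on each element of $T_0$. Let $\beta,\gamma$ be bounded, and put
$$Lw=\beta\cdot\nabla w+\gamma w,\qquad b(w,v)=(A\nabla w,\nabla v)+(Lw,v).$$
We assume that $b$ induces an isomorphism $H_0^1(\Omega)\to H^{-1}(\Omega)$. For $f\in L^2(\Omega)$, let $u\in H_0^1(\Omega)$ solve $b(u,v)=(f,v)$ for all $v\in H^1_0(\Omega)$.

Fix $p\ge0$ and $r\ge p+d$, and put $s=r-d-1\ge p-1$. Let $S_T=P^{p+1}(T)\cap H_0^1(\Omega)$. Let $RT_T\subset H(\operatorname{div};\Omega)$ be the Raviart–Thomas space of order $p$. Its normal traces $\hat\tau$ are the facewise polynomials of degree $p$, and we write $\langle\hat\tau,v\rangle=\sum_K\langle\tau\cdot n,v\rangle_{\partial K}$.

The test space $V_T=P^r(T)$ carries the inner product
$$(v,v')_V=(B\nabla v,\nabla v')+\kappa(v,v'),$$
where $\kappa>0$ and $B$ satisfies the same assumptions as $A$.

The DPG solution $(u_T,\hat\sigma_T)$ minimises the $V_T'$ norm of $v\mapsto(f,v)-b(w,v)+\langle\hat\tau,v\rangle$ over all $w\in S_T$ and all discrete traces $\hat\tau$. Let $\varepsilon_T\in V_T$ be the Riesz representative of the minimal residual. The built-in indicators are
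$$\eta_T(K)^2=\|\varepsilon_T\|_{V,K}^2+\operatorname{osc}_T(K)^2,\qquad \operatorname{osc}_T(K)=h_K\|(1-\Pi^s)(f-Lu_T)\|_K .$$
The estimator is equivalent to the total error; see (17). The oscillation vanishes for piecewise polynomial data on $T_0$ if $r$ is large enough.

**Theorem 1 (DPG).** *Assume one of the following:*

- *(a) $b$ is coercive on $H_0^1(\Omega)$;*
- *(b) $\beta$ and $\gamma$ are constant on each element of $T_0$, and $r\ge p+d+2$.*

*Then (LC) holds for every $\theta\in(0,1]$. There is $\theta_*>0$ such that (IO) holds for every $\theta\le\theta_*$. The constants are independent of $f\in L^2(\Omega)$, and $T_0$ need not be fine.*

For piecewise constant $A$, each time step of the scheme in [FHK] with step size $k$ falls under (a). Take $r=p+d$, $B=A$, $\kappa=1/k$, reaction coefficient $\gamma+1/k$, and right-hand side $f^n+u_h^{n-1}/k$. Case (b) includes indefinite problems.

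For the least-squares method, put $\mathcal L(w,\tau)=(A\nabla w-\tau,\ Lw-\operatorname{div}\tau)$. The pair $(u_T,\sigma_T)$ minimises $\|(0,f)-\mathcal L(w,\tau)\|$ over $S_T\times RT_T$, and $\eta_T(K)=\|(0,f)-\mathcal L(u_T,\sigma_T)\|_K$.

**Theorem 2 (least squares).** *Let $d\in\{2,3\}$, and let $\beta,\gamma,f$ be polynomials of a fixed degree on each element of $T_0$. Then (LC) holds for every $\theta\in(0,1]$, and (IO) holds for all sufficiently small $\theta$.*

Some restriction on $f$ is necessary here. If $f$ is orthogonal to all piecewise polynomials of high degree on a very fine uniform mesh, then $\eta_T=\|f\|$ on every coarser mesh.

**Theorem 3 (Galerkin).** *Consider the Galerkin method in $S_T$ for $-\Delta u=f\in L^2(\Omega)$ with the standard residual indicators, in any dimension $d\ge2$. Then (IO) holds:*

1. *for the loop above, with any $p\ge0$ and any $\theta\in(0,1)$;*
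2. *for $p=0$ and maximum marking, $M_\ell=\{K:\eta_\ell(K)\ge\theta\max_{K'}\eta_\ell(K')\}$, with any $\theta\in(0,1]$. In this case, as in [Li], marked elements are refined by a fixed number of generations that creates a vertex inside each of their faces.*

**Scope.** I do not remove the restriction $\theta\le\theta_*$ from the optimality statements of Theorems 1 and 2. The constants depend on the coefficients, and hence on $k$ in the time-stepping application. Discrete problems are solved exactly. Ultraweak DPG formulations are not treated.

## 3. Three properties

Let $H=L^2(\Omega)^d\times L^2(\Omega)$. For $y=(Y,Y_0)$ and $y'=(Y',Y_0')$, put
$$(y,y')_H=(BY,Y')+\kappa(Y_0,Y_0').$$
We write $|y|$ for the norm, and $|y|_{\mathcal S}$ for the norm over the union of a set $\mathcal S$ of simplices.

For DPG, put $Jv=(\nabla v,v)$ and $y_T=J\varepsilon_T$. For least squares, put $y_T=(0,f)-\mathcal L(u_T,\sigma_T)$, $B=I$, $\kappa=1$ and $\operatorname{osc}_T=0$, and take $r$ large enough. In both cases
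$$y_T\in P^r(T)^{d+1},\qquad\eta_T(K)^2=|y_T|_K^2+\operatorname{osc}_T(K)^2 .$$

Call a nonnegative function $e$ on simplices *superadditive* if $e(K_1)^2+e(K_2)^2\le e(K)^2$ whenever $K_1,K_2$ are the children of $K$. Sections 7 and 8 verify the following properties.

**(P1) Localisation.** There is a mesh-independent superadditive $e$ such that, for all $T\in\mathbb T$,
$$e(T)\lesssim\eta_T,\qquad\eta_T^2\lesssim\sum_{K\in T}e(\omega_K)\,\eta_T(\omega_K).$$

**(P2) Stalling.** For all $\delta>0$ and $W\in\mathbb N$ there is $N$ with the following property. For every $\ell$ there is $i\in[\ell,\ell+N-W]$ such that
$$|y_m-y_i|\le\delta\eta_\ell\quad(i\le m\le i+W),\qquad\operatorname{osc}_m(T_m\setminus T_{m+1})\le\delta\eta_\ell\quad(i\le m<i+W).$$

**(P3) Sparse duality.** For every $\delta>0$ there is $D\in\mathbb N$ with the following property. Let $T\le T'$, and let $\varphi\in P^r(T)^{d+1}$ be supported on $n$ elements of $T$. Then there is a set $\mathcal S\subset T'$ of at most $Dn$ elements, each of depth less than $D$ over $T$, such that
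$$|(y_{T'},\varphi)_H|\le\big(\delta|y_{T'}|+D|y_{T'}|_{\mathcal S}\big)|\varphi| .$$

By Cauchy–Schwarz and superadditivity, (P1) gives a constant $C_0\ge1$ with
$$\eta_T\simeq e(T),\qquad\eta_{T'}\le C_0\eta_T\quad(T\le T').\tag{3}$$

## 4. Linear convergence

**Proposition 4.** *(P1)–(P3) imply (LC) for every $\theta\in(0,1]$.*

The idea is as follows. If the estimator does not decrease, the residual nearly freezes for many steps. Marking then splits it into ever smaller pieces. By (P3), a frozen residual cannot be spread so thinly.

*Proof.* By (3), it suffices to find $N$ with $\eta_{\ell+N}\le\eta_\ell/2$ for all $\ell$.

**Step 0: constants.** Equivalence of norms on polynomials gives $C_1\ge1$ such that
$$|y|_{K'}^2\le C_12^{-j}|y|_K^2\tag{4}$$
whenever $y$ has degree at most $r$ on $K$ and $K'$ lies $j$ generations below $K$.

Put $\vartheta=\theta/(8C_0)$, and let $D$ be given by (P3) for the tolerance $\vartheta/(4C_0)$. Set
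$$\lambda=\frac{\vartheta}{16C_0D^{3/2}},\quad g=1+\log_2\frac{C_1}{\lambda^2},\quad W=D+\Big\lceil\frac{gC_0^2}{\vartheta^2}\Big\rceil,\quad\delta=\frac{\vartheta}{16D^{3/2}} .$$
Let $N$ be given by (P2) for these $\delta$ and $W$.

Suppose that $\eta_{\ell+N}>\eta_\ell/2$, and normalise $\eta_\ell=1$. By (3), $1/(2C_0)\le\eta_m\le C_0$ for $\ell\le m\le\ell+N$. In particular $\eta_m(M_m)\ge4\vartheta$.

**Step 1: the frozen residual.** Take $i$ from (P2). Put $\rho(K)=|y_i|_K$ for the elements of $T_i$ and all their descendants. For $i\le m<i+W$, (P2) and the triangle inequality give
$$\sum_{K\in T_m}\big(\rho(K)-\eta_m(K)\big)_+^2\le\delta^2,\qquad\sum_{K\in M_m}\big(\eta_m(K)-\rho(K)\big)^2\le4\delta^2 .\tag{5}$$
Hence $\rho(M_m)\ge3\vartheta$.

Let $t>0$ be the largest number such that $\mathcal Z=\{K\in T_i:\rho(K)\ge t\}$ satisfies $\rho(\mathcal Z)\ge\vartheta$. Then $n:=\#\mathcal Z\le C_0^2/t^2$. Since $t$ is maximal and $\rho$ does not increase from parent to child,
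$$\rho(\{K\in T_m:\rho(K)>t\})<\vartheta\qquad(m\ge i).\tag{6}$$

**Step 2: the marking threshold is often low.** Call a step $m\in[i,i+W)$ *high* if $\eta_m(K)>2\lambda t$ for all $K\in M_m$, and *low* otherwise.

In a high step, a marked element with $\rho(K)<\lambda t$ satisfies $\rho(K)\le\eta_m(K)-\rho(K)$. By (5), such elements contribute at most $4\delta^2\le\vartheta^2$ to $\rho(M_m)^2\ge9\vartheta^2$. By (6), the marked elements with $\lambda t\le\rho(K)\le t$ therefore contribute at least $\vartheta^2$.

By (4), almost every point of $\Omega$ lies in at most $g$ simplices with $\lambda t\le\rho(K)\le t$. The sum of $\rho(K)^2$ over all these simplices is thus at most $gC_0^2$. Each simplex is marked at most once, so there are at most $gC_0^2/\vartheta^2$ high steps. Hence there are at least $D$ low steps. Fix $D$ of them.

**Step 3: elements of small depth carry little residual.** In a low step, every unmarked element has $\eta_m(K)\le2\lambda t$, because the largest indicators are marked first. If such an element has $\rho(K)>4\lambda t$, then $\rho(K)\le2(\rho(K)-\eta_m(K))$.

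Let $\mathcal X$ be the collection of unmarked elements with $\rho(K)>4\lambda t$ from the $D$ chosen steps. By (5), $|y_i|_{\mathcal X}\le2\delta\sqrt D$.

Let $K\in T_{i+W}$ have depth less than $D$ over $T_i$. In one of the $D$ chosen steps, the element containing $K$ was unmarked. Hence either $\rho(K)\le4\lambda t$, or $K$ lies in a member of $\mathcal X$. For any set $\mathcal S$ of at most $Dn$ such elements, it follows that
$$|y_{i+W}|_{\mathcal S}\le\delta+2\delta\sqrt D+4\lambda t\sqrt{Dn}\le\delta+2\delta\sqrt D+4\lambda C_0\sqrt D .\tag{7}$$

**Step 4: contradiction.** Let $\varphi$ equal $y_i$ on $\mathcal Z$ and zero elsewhere. Then
$$|\varphi|^2=(y_i,\varphi)_H\le\delta|\varphi|+(y_{i+W},\varphi)_H .$$
Apply (P3) with $T=T_i$ and $T'=T_{i+W}$, and use (7). This gives
$$\vartheta\le|\varphi|\le\frac\vartheta4+\delta\,(1+D+2D^{3/2})+4\lambda C_0D^{3/2}\le\frac{3\vartheta}4,$$
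a contradiction. ∎

## 5. Instance optimality

We use the comparison property that goes back to Stevenson [S07]:

**(C)** There is $\mu>0$ such that $\#M_j\lesssim\#\hat T-\#T_j$ whenever $T_j\le\hat T\in\mathbb T$ and $\eta_{\hat T}\le\mu\eta_j$.

**Lemma 5.** *(P1) implies that there is $\theta_*>0$ such that (C) holds for all $\theta\le\theta_*$.*

*Proof.* Let $\mathcal R=T_j\setminus\hat T$. Then $e(T_j\setminus\mathcal R)\le e(\hat T)\lesssim\mu\eta_j$. By (P1) and (2),
$$\eta_j^2\le C\big(\eta_j\,\eta_j(\mathcal R^+)+\mu\eta_j^2\big).$$
With $\mu=\theta_*=1/(2C)$ we get $\eta_j(\mathcal R^+)\ge\theta_*\eta_j$. Since $M_j$ has minimal cardinality, $\#M_j\le\#\mathcal R^+\lesssim\#\mathcal R\le\#\hat T-\#T_j$. ∎

The classical proof applies (C) to the overlay of $T_j$ with a competitor mesh. We keep only those bisections of the competitor that the algorithm itself performs soon afterwards. The lattice structure of $\mathbb T$ used here also underlies [DKS].

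Let $\mathcal N(T)$ be the set of simplices bisected in passing from $T_0$ to $T$, so that $\#\mathcal N(T)=\#T-\#T_0$. The overlay corresponds to the union of these sets. Let $T\wedge T'$ be the partition corresponding to their intersection. Each element of $T\wedge T'$ belongs to $T$ or to $T'$, and is a union of elements of each.

This partition is conforming. It suffices to consider two of its elements $K\in T$ and $K'\in T'$. Since $K'$ is a union of elements of $T$, the set $K\cap K'$ is a union of subsimplices of $K$. Being convex, it is empty or a single subsimplex of $K$. By symmetry the same holds for $K'$.

Fix a competitor $T^*\in\mathbb T$. Let $n_j$ be the number of members of $\mathcal N(T^*)$ bisected in the step $T_j\to T_{j+1}$. For $j\le m$ put
$$T_{j,m}=(T_j\oplus T^*)\wedge T_m\ \ge\ T_j .$$
Every element of $T_{j,m}$ belongs to $T_m$ or to the refinement $T_j\oplus T^*$ of $T^*$. Hence, for every superadditive $e$,
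$$e(T_{j,m})\le e(T^*)+e(T_m),\qquad\#T_{j,m}-\#T_j=\sum_{i=j}^{m-1}n_i,\qquad\sum_{i\ge0}n_i\le\#T^*-\#T_0 .\tag{8}$$

**Proposition 6.** *Suppose that $\eta_T\simeq e(T)$ for a superadditive $e$, and that (LC) and (C) hold. Then (IO) holds.*

*Proof.* Suppose $\eta_{T^*}\le c\,\eta_\ell$. For $j<\ell$, (8) and (LC) give
$$\eta_{T_{j,j+N}}\lesssim\eta_{T^*}+\eta_{j+N}\lesssim(c+q^N)\eta_j .$$
Fix $c$ small and $N$ large, so that (C) applies to $T_{j,j+N}$. By (1) and (8),
$$\#T_\ell-\#T_0\lesssim\sum_{j<\ell}\#M_j\lesssim\sum_{j<\ell}\ \sum_{i=j}^{j+N-1}n_i\le N(\#T^*-\#T_0).$$
Thus, if $T_\ell\ne T_0$ and $\#T^*-\#T_0$ is at most a sufficiently small fraction of $\#T_\ell-\#T_0$, then $\eta_{T^*}>c\,\eta_\ell$. If $T_\ell=T_0$, the only competitor in (IO) is $T_0$. ∎

For Theorems 1 and 2 it remains to verify (P1)–(P3).

## 6. Sparse approximation of dual solutions

**Lemma 7.** *For every $\delta>0$ there is $D$ with the following property. Let $T\le T'$, and let $\Gamma=(G,G_0)\in P^r(T)^{d+1}$ be supported on $n$ elements of $T$, with $\|\Gamma\|=1$. Let $z\in H_0^1(\Omega)$ solve*
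$$b(z,v)=(G,\nabla v)+(G_0,v)\qquad(v\in H_0^1(\Omega)).\tag{9}$$
*For $K\in T'$, with $\Pi^0$ taken on $T'$, put*
$$\alpha(K)=\|(1-\Pi^0)\nabla z\|_K+\|(1-\Pi^0)\Gamma\|_K+h_K\big(\|z\|_{1,K}+\|\Gamma\|_K\big).$$
*Then $\alpha(T')\lesssim1$. Moreover, $\alpha(T'\setminus\mathcal S)\le\delta$ for some set $\mathcal S\subset T'$ of at most $Dn$ elements, each of depth less than $D$ over $T$.*

The proof uses a truncated Richardson iteration in frame coordinates, a device from adaptive wavelet methods [S03].

*Proof.* The first claim follows from $\|z\|_1\lesssim1$.

Call a subset of $T'$ *admissible* if it has at most $C_\delta n$ elements, all of depth at most $C_\delta$. Here $C_\delta$ denotes constants that may depend on $\delta$. It suffices to show that each term of $\alpha$ has $\ell^2$ norm $O(\delta)$ outside some admissible set.

Let $\mathcal U_j$ be the uniform mesh of generation $dj$. Its mesh size is comparable to $2^{-j}$.

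**Step 1: the easy terms.** The elements with $h_K>\delta$ form an admissible set. Outside it, the third term is $O(\delta)$.

The elements of depth less than $j$ inside the $n$ given elements number at most $2^jn$. Outside them, the second term is $O(2^{-j/d})$ by the Poincaré and inverse inequalities. We choose $j$ so that this is $O(\delta)$.

Write $z=z_0+z_1$ with $z_0,z_1\in H_0^1(\Omega)$ defined by
$$(A\nabla z_0,\nabla v)=(G_0-Lz,v),\qquad(A\nabla z_1,\nabla v)=(G,\nabla v).$$
The embedding $L^2\subset H^{-1}$ is compact, so $z_0$ lies in a fixed compact subset of $H_0^1(\Omega)$. It is therefore within $\delta$ of a piecewise affine function on $\mathcal U_j$, for some $j=j(\delta)$. Hence $(1-\Pi^0)\nabla z_0$ has norm at most $\delta$ outside the admissible set of elements of generation less than $dj$. It remains to treat $z_1$.

**Step 2: a frame.** Let $\Lambda$ index the interior vertices $x_\lambda$ of all the meshes $\mathcal U_j$, and write $|\lambda|=j$ for the level. Let $\psi_\lambda$ be the corresponding hat function multiplied by $2^{j(d/2-1)}$. The stability of the BPX splitting [Os] states that
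$$\Psi:\ell^2(\Lambda)\to H_0^1(\Omega),\qquad\Psi\mathbf c=\sum_\lambda c_\lambda\psi_\lambda,$$
is bounded and surjective.

Take adjoints with respect to $(A\nabla\cdot,\nabla\cdot)$. Put $\mathbf A=\Psi^*\Psi$ and $\mathbf g=\Psi^*z_1$, so that $g_\lambda=(G,\nabla\psi_\lambda)$.

Let $Q$ be a polynomial vector field of degree at most $r$ on a simplex $K$, and let $2^jh_K\gtrsim1$. For $|\lambda|=j$ we have $\|\psi_\lambda\|\lesssim2^{-j}$ and $\|\psi_\lambda\|_{\partial K}^2\lesssim2^{-j}$. Integration by parts, inverse estimates for $Q$, and the bounded overlap of the supports give
$$\sum_{|\lambda|=j}|(Q,\nabla\psi_\lambda)_K|^2\lesssim(2^jh_K)^{-1}\|Q\|_K^2 .\tag{10}$$

**Step 3: compressing $\mathbf g$.** Let $\bar h$ be the continuous piecewise affine function on $T$ with nodal values $\bar h(x)=\max_{K\ni x}h_K$. Then $\bar h\simeq h_K$ on $K\in T$, and $|\nabla\bar h|\lesssim1$. Thus $\bar h$ varies by $O(2^{-|\lambda|})$ on $\operatorname{supp}\psi_\lambda$. For large $E$ put
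$$\Lambda_E=\{\lambda:\bar h(x_\lambda)\le E\,2^{-|\lambda|}\}.$$

If $\lambda\notin\Lambda_E$, every $K\in T$ overlapping $\operatorname{supp}\psi_\lambda$ has $h_K\simeq\bar h(x_\lambda)>E2^{-|\lambda|}$. By comparing volumes, there are $O(1)$ such elements. Hence (10) gives
$$\sum_{\lambda\notin\Lambda_E}|g_\lambda|^2\lesssim\sum_{K\in T}\ \sum_{j:\,2^jh_K\gtrsim E}(2^jh_K)^{-1}\|G\|_K^2\lesssim E^{-1}.$$

If $\lambda\in\Lambda_E$, every such $K$ has $2^{|\lambda|}h_K\lesssim E$. Since $\sum_{|\lambda|=j}|\nabla\psi_\lambda|\lesssim2^{jd/2}$ pointwise,
$$\sum_{\lambda\in\Lambda_E}|g_\lambda|\lesssim\sum_{K\in T}\ \sum_{j:\,2^jh_K\lesssim E}(2^jh_K)^{d/2}\|G\|_K\lesssim E^{d/2}\sqrt n .$$

**Step 4: compressing $\mathbf A$.** Let $j\ge i$. Apply (10) on the elements of $\mathcal U_i$ with $Q=A\nabla\sum_{|\lambda|=i}c_\lambda\psi_\lambda$. Each support of level $j$ overlaps $O(1)$ of these elements. So the block of $\mathbf A$ coupling levels $i$ and $j$ has norm $O(2^{-|i-j|/2})$.

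Let $\mathbf A_m$ keep only the blocks with $|i-j|\le m$. Then $\|\mathbf A-\mathbf A_m\|\lesssim2^{-m/2}$. The entries of $\mathbf A_m$ are bounded, and the number of nonzero entries per column is bounded in terms of $m$. Thus $\mathbf A_m$ is bounded on $\ell^1$.

Nonzero entries couple only overlapping supports. Hence $\mathbf A_m$ maps vectors supported in $\Lambda_E$ to vectors supported in $\Lambda_{E'}$, where $E'$ depends only on $E$ and $m$.

**Step 5: Richardson iteration.** The operator $\Psi\Psi^*$ is bounded and positive definite. With $\varpi=\|\Psi\|^{-2}$ we have $\|1-\varpi\Psi\Psi^*\|<1$. Therefore
$$z_1=\varpi\sum_{i\ge0}\Psi(1-\varpi\mathbf A)^i\mathbf g,$$
with geometric convergence in $H^1_0(\Omega)$.

Choose first $I$, and then $m$ and $E$, large in terms of $\delta$. By Steps 3 and 4, the vector
$$\mathbf c=\varpi\sum_{i<I}(1-\varpi\mathbf A_m)^i\,(\mathbf g|_{\Lambda_E})$$
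satisfies $\|z_1-\Psi\mathbf c\|_1\le\delta$ and $\|\mathbf c\|_{\ell^1}\le C_\delta\sqrt n$. It is supported in $\Lambda_{E''}$ for some $E''\le C_\delta$.

Delete the entries of modulus below $\delta^2/\|\mathbf c\|_{\ell^1}$. This changes $\mathbf c$ by at most $\delta$ in $\ell^2$, and leaves at most $C_\delta n$ entries.

Suppose a remaining $\psi_\lambda$ is not affine on $K\in T'$. Then $K$ contains one of the $O(1)$ simplices of $\mathcal U_{|\lambda|}$ that form $\operatorname{supp}\psi_\lambda$. Hence $x_\lambda\in K$ and $h_K\gtrsim2^{-|\lambda|}\ge\bar h(x_\lambda)/E''$, which bounds the depth of $K$ over $T$.

These elements therefore form an admissible set. On every other element the approximation of $z_1$ is affine. So $(1-\Pi^0)\nabla z_1$ has norm $O(\delta)$ outside this set. ∎

## 7. The DPG method: proof of Theorem 1

### 7.1 Tools

Put $\|v\|_{*,K}=h_K^{-1}\|v\|_K+\|\nabla v\|_K$. For $m\ge1$, nodal averaging with zero boundary values maps $v\in P^m(T)$ to $\mathcal Av\in P^m(T)\cap H_0^1(\Omega)$. It satisfies [KP]
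$$\|v-\mathcal Av\|_{*,K}\lesssim h_K^{-1/2}\sum_{F\cap K\ne\emptyset}\|[v]\|_F .$$
Here $F$ runs over faces, and the jump on a boundary face is the trace.

For $w\in H_0^1(\Omega)$, take its elementwise best approximation of degree $p+1$ in the $H^1$ seminorm, with the same element means as $w$. Let $\mathcal Iw\in S_T$ be its nodal average. The trace and Poincaré inequalities give Veeser's localisation estimate [Ve]:
$$\|w-\mathcal Iw\|_{*,K}^2\lesssim\sum_{K'\in\omega_K}\min_{q\in P^{p+1}}\|\nabla(w-q)\|_{K'}^2 .\tag{11}$$

Let $N_T\subset V_T$ consist of the functions whose jumps are orthogonal to $P^p(F)$ on every face $F$. Equivalently, $\langle\hat\tau,v\rangle=0$ for all discrete traces. The DPG optimality conditions are
$$\begin{gathered}(\varepsilon_T,v)_V+b(u_T,v)-\langle\hat\sigma_T,v\rangle=(f,v)\quad(v\in V_T),\\ \varepsilon_T\in N_T,\qquad b(w,\varepsilon_T)=0\quad(w\in S_T).\end{gathered}\tag{12}$$

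We need a Fortin operator as in [GQ] and a moment-preserving smoother as in [VZ]. Let $b_F$ and $b_K$ be the face and element bubbles, of degrees $d$ and $d+1$. For broken $v\in H^1(T)$ define
$$\mathcal Qv|_K=\sum_{F\subset\partial K}b_Fq_F+b_Kq_K\in P^r(K).$$
First $q_F\in P^p(F)$, extended polynomially to $K$, is chosen to match the moments of $v$ on $F$ up to degree $p$. Then $q_K\in P^s(K)$ is chosen to match the moments on $K$ up to degree $s$. By scaling, $\|\mathcal Qv\|_{*,K}\lesssim\|v\|_{*,K}$. The trace of $\mathcal Qv$ on $F$ depends only on these moments of $v$ on $F$.

Put
$$\mathcal Fv=\Pi^0v+\mathcal Q(v-\Pi^0v),\qquad\mathcal Ev=\mathcal Av+\mathcal Q(v-\mathcal Av).$$
Then $\mathcal F$ maps $H_0^1(\Omega)$ into $N_T$, and $\mathcal E$ maps $N_T$ into $H_0^1(\Omega)$. Using Poincaré's inequality, and the zero mean of the jumps in $N_T$, we get
$$\|v-\mathcal Fv\|_{*,K}\lesssim\|\nabla v\|_K\quad(v\in H^1(T)),\qquad\|v-\mathcal Ev\|_{*,K}\lesssim\|\nabla v\|_{\omega_K}\quad(v\in N_T).\tag{13}$$

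Let $\xi$ be either difference in (13). Its face moments up to degree $p$ and its element moments up to degree $s\ge p-1$ vanish. Integration by parts shows that, for $\chi\in P^p(T)^d$ and $w\in S_T$,
$$(\chi,\nabla\xi)=0,\qquad(f,\xi)-b(w,\xi)=\big((1-\Pi^s)(f-Lw),\xi\big).\tag{14}$$

Next, we have the discrete stability estimate
$$\|w\|_1\lesssim\sup_{0\ne v\in N_T}\frac{b(w,v)}{\|v\|_V}\qquad(w\in S_T).\tag{15}$$
In case (a) take $v=w$. In case (b), $Lw\in P^s(T)$, so $b(w,\mathcal Fv)=b(w,v)$ for all $v\in H_0^1(\Omega)$, and (15) follows from the continuous inf-sup condition. Estimate (15) and testing with face bubbles show that the DPG solution is unique.

Let $\hat\sigma$ be the normal trace of $A\nabla u$. For $v\in H^1(T)$, (12)–(14) give
$$\begin{aligned}b(u-u_T,v)-\langle\hat\sigma-\hat\sigma_T,v\rangle&=(\varepsilon_T,\mathcal Fv)_V+\big((1-\Pi^s)(f-Lu_T),v-\mathcal Fv\big)\\&\lesssim\sum_K\eta_T(K)\|v\|_{1,K}.\end{aligned}\tag{16}$$
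Take first $v\in H_0^1(\Omega)$, then general $v$. For the converse bound, take $v=\varepsilon_T$ in (12). This recovers the equivalence of [CDG]:
$$\eta_T\simeq\|u-u_T\|_1+\|\hat\sigma-\hat\sigma_T\|_{H^1(T)'}+\operatorname{osc}_T(T).\tag{17}$$

Finally, let $R_T=f+\operatorname{div}(A\nabla u_T)-Lu_T$ elementwise. The first equation of (12) reads
$$(\varepsilon_T,v)_{V,K}=(R_T,v)_K+\langle\hat\sigma_T-A\nabla u_T\cdot n,v\rangle_{\partial K}\qquad(v\in P^r(K)).\tag{18}$$
Test with $v=b_K\Pi^sR_T$, and note that $(1-\Pi^s)R_T=(1-\Pi^s)(f-Lu_T)$. This yields
$$h_K\|R_T\|_K\lesssim\eta_T(K).\tag{19}$$

### 7.2 Proof of (P1)

Define
$$e(K)^2=\min_{q\in P^{p+1}(K)}\Big(\|u-q\|_{1,K}^2+h_K^2\|(1-\Pi^s)(f-Lq)\|_K^2\Big).$$
Restricting $q$ to the children shows that $e$ is superadditive. Taking $q=u_T|_K$ and using (17) gives $e(T)\lesssim\eta_T$. By the triangle inequality, every $w\in S_T$ satisfies
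$$h_K\|(1-\Pi^s)(f-Lw)\|_K\lesssim e(K)+\|u-w\|_{1,K}.\tag{20}$$

Write $\Sigma=\sum_Ke(\omega_K)\eta_T(\omega_K)$, $\varepsilon=\varepsilon_T$ and $w=\mathcal Iu$. By (11), $\|u-w\|_{1,K}\lesssim e(\omega_K)$. By (12)–(14) and (20),
$$\|\varepsilon\|_V^2=(f,\varepsilon)-b(w,\varepsilon)=b(u-w,\mathcal E\varepsilon)+\big((1-\Pi^s)(f-Lw),\varepsilon-\mathcal E\varepsilon\big)\lesssim\Sigma .$$

In case (b), $\operatorname{osc}_T(K)=h_K\|(1-\Pi^s)f\|_K\le e(K)$. Hence $\operatorname{osc}_T(T)^2\le\Sigma$, and (P1) follows.

In case (a), (20) gives $\operatorname{osc}_T(T)^2\lesssim\Sigma+\eta_T\|u-u_T\|_1$. We also have $\|w-u_T\|_1\lesssim\eta_T$. Coercivity, (12) and (16) now give
$$\|u-u_T\|_1^2\lesssim b(u-u_T,u-w)+(\varepsilon,w-u_T)_V\lesssim\Sigma+\Sigma^{1/2}\eta_T .$$
If $\eta_T>0$, the ratio $x=\Sigma/\eta_T^2$ thus satisfies $1\lesssim x+(x+\sqrt x)^{1/2}$. So $x\gtrsim1$. ∎

### 7.3 Proof of (P3)

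For $\varphi=(\Phi,\Phi_0)\ne0$, put $\Gamma=(G,G_0)=(B\Phi,\kappa\Phi_0)$, and normalise $\|\Gamma\|=1$. Let $z$ and $\alpha$ be as in Lemma 7. On $T'$, put $\varepsilon=\varepsilon_{T'}$, $\xi=\varepsilon-\mathcal E\varepsilon$ and $w=\mathcal Iz$.

Use (9) with $v=\mathcal E\varepsilon$, the identity $b(w,\varepsilon)=0$, and (14). They give
$$(y_{T'},\varphi)_H=(G,\nabla\varepsilon)+(G_0,\varepsilon)=\big((1-\Pi^0)G,\nabla\xi\big)+(G_0-Lw,\xi)+b(z-w,\mathcal E\varepsilon).$$
By (11), (13) and (2), with the set $\mathcal S$ from Lemma 7,
$$|(y_{T'},\varphi)_H|\lesssim\sum_{K\in T'}\alpha(\omega_K)\,|y_{T'}|_{\omega_K}\lesssim|y_{T'}|_{\mathcal S^+}+\delta|y_{T'}| .$$
Touching elements of $T'$ have touching or equal ancestors in $T$, so their depths differ by $O(1)$. Thus $\mathcal S^+$ satisfies (P3) after adjusting $\delta$ and $D$. ∎

### 7.4 DPG as a Galerkin method on nested spaces

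The constrained spaces $N_T$ are not nested, and the DPG equations do not see the interior degrees of freedom of $RT_T$. We remove both difficulties by enlarging the test space without changing the method. Put
$$\mathcal Y_T=JV_T+\big(P^{p-1}(T)^d\times\{0\}\big),\qquad X_T=\mathcal Y_T\times S_T\times RT_T .$$
These spaces are nested under refinement. The space $\mathcal Y_T$ is a product of local spaces, and it contains $\{0\}\times P^p(T)$.

On $X=H\times H_0^1(\Omega)\times H(\operatorname{div};\Omega)$, define the bounded, mesh-independent form
$$\mathfrak B\big((y,w,\tau),(y',w',\tau')\big)=(y,y')_H+(\mathcal L(w,\tau),y')+(\mathcal L(w',\tau'),y).$$
The last two products are in $L^2(\Omega)^{d+1}$. Note that $(\mathcal L(w,\tau),Jv)=b(w,v)-\langle\hat\tau,v\rangle$.

**Lemma 8.** *The form $\mathfrak B$ is inf-sup stable on $X_T$, uniformly in $T$. The solution $x_T\in X_T$ of*
$$\mathfrak B(x_T,x')=((0,f),y')\qquad\big(x'=(y',w',\tau')\in X_T\big)$$
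*is $x_T=(J\varepsilon_T,u_T,\sigma_T)$, where $\sigma_T$ has normal trace $\hat\sigma_T$.*

*Proof.* A local Raviart–Thomas function is determined by its normal traces and its moments against $(P^{p-1})^d$. Testing the traces with face bubbles and scaling gives
$$\|\tau\|_K\lesssim\|\Pi^{p-1}\tau\|_K+\sup_{0\ne v\in P^r(K)}\frac{\langle\tau\cdot n,v\rangle_{\partial K}}{\|v\|_{*,K}} .\tag{21}$$

For $(w,\tau)\in S_T\times RT_T$, let $M=\sup_{0\ne y\in\mathcal Y_T}(\mathcal L(w,\tau),y)/|y|$. Taking $y\in JN_T$ gives $\|w\|_1\lesssim M$ by (15). Therefore $|(\mathcal L(0,\tau),y)|\lesssim M|y|$ for all $y\in\mathcal Y_T$.

Now take in turn $y=(0,\operatorname{div}\tau)$, $y=(\Pi^{p-1}\tau,0)$ and $y\in JV_T$. With (21) this gives $\|\tau\|_{H(\operatorname{div})}\lesssim M$. Since $(\cdot,\cdot)_H$ is coercive, Brezzi's theorem yields uniform stability.

Write the first component of $x_T$ as $Jv+(\chi,0)$ with $\chi\in P^{p-1}(T)^d$. Test with $(0,0,\tau')$, where all normal traces of $\tau'$ vanish. This gives $(\tau',\chi)=0$. The interior moments of $\tau'$ are arbitrary, so $\chi=0$. The remaining equations then include (12). ∎

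The next lemma replaces orthogonality. It is a variant of Feischl's relaxed quasi-orthogonality [Fe] and of the Gurarii–James estimates for bases [Ja].

**Lemma 9.** *Let $P_0,\dots,P_n$ be operators on a Hilbert space with $P_iP_j=P_{\min(i,j)}$ and $\|P_i\|\le M$, where $M\ge1$ and $n$ is a power of two. There is $\nu=\nu(M)<1$ such that*
$$\sum_{i=1}^n\|(P_i-P_{i-1})x\|\le2Mn^\nu\|x\| .$$

*Proof.* The left side equals $(x,\sum_iv_i)$, where $v_i=(P_i-P_{i-1})^*e_i$ for suitable unit vectors $e_i$. Thus $\|v_i\|\le2M$.

Let $v$ be a sum of some $v_i$ with $i\le j$, and $v'$ a sum of some $v_i$ with $i>j$. Then $P_j^*(v+tv')=v$, so $\|v\|\le M\|v+tv'\|$ for all real $t$. Minimising over $t$ gives $|(v,v')|\le c\|v\|\|v'\|$ with $c=(1-M^{-2})^{1/2}<1$. Hence
$$\|v+v'\|\le(2+2c)^{1/2}\max(\|v\|,\|v'\|).$$
Induction over dyadic blocks proves the claim with $\nu=\frac12\log_2(2+2c)$. ∎

### 7.5 Proof of (P2)

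The case $\eta_\ell=0$ is trivial by (3), so normalise $\eta_\ell=1$. Then $\eta_m\lesssim1$ for $m\ge\ell$. It suffices to prove (P2) with $O(\delta)$ in place of $\delta$.

We may assume that $W$ is a power of two. Divide the steps after $\ell$ into blocks of $n$ steps, where $n\ge W$ is a power of two chosen in Step 3.

**Step 1: a block with little oscillation.** Put $o(K)=h_K\|(1-\Pi^{p-1})(f-Lu)\|_K$. By (17) and (19), $o(T_\ell)\lesssim1$. Because of the factor $h_K$,
$$(1-2^{-2/d})\,o(T\setminus\hat T)^2\le o(T)^2-o(\hat T)^2\qquad(T\le\hat T).$$

For a block with first mesh $T$ and last mesh $\hat T$, put $\mathcal R=T\setminus\hat T$. By telescoping, only $O(\delta^{-2})$ blocks have $o(\mathcal R)>\delta$. The number of simplices with $h_K>\delta$ is bounded in terms of $\delta$, and each lies in $\mathcal R$ for at most one block.

So among the first $C_\delta$ blocks there is one with $o(\mathcal R)\le\delta$ and $h_K\le\delta$ for all $K\in\mathcal R$. Fix this block, and put $N=C_\delta n$.

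For $T_m$ in the block, each element of $T_m\setminus\hat T$ lies in an element of $\mathcal R$. Hence
$$\sum_{K\in T_m\setminus\hat T}h_K^2\|(1-\Pi^{p-1})(f-Lu_m)\|_K^2\lesssim o(\mathcal R)^2+\delta^2\|u-u_m\|_1^2\lesssim\delta^2 .\tag{22}$$
Since $s\ge p-1$, this proves the oscillation bound of (P2) for every step of the block.

**Step 2: splitting the residual.** On the first mesh $T$, put
$$Z=\sigma_T-A\nabla u_T-B\nabla\varepsilon_T,\qquad Z_0=f-Lu_T+\operatorname{div}\sigma_T-\kappa\varepsilon_T .$$
For $T_m$ in the block and $x'=(y',w',\tau')\in X_{T_m}$,
$$\mathfrak B(x_{T_m}-x_T,x')=((Z,Z_0),y')-(\mathcal L(w',\tau'),J\varepsilon_T).\tag{23}$$

By Lemma 8, $(Z,Z_0)$ is $L^2$-orthogonal to $\mathcal Y_T$ on each element. So only the elements of $\mathcal R$ contribute to the first term on the right of (23). Moreover, $\Pi^{p-1}Z=0$ and $\Pi^pZ_0=0$.

Apply (21) to $\tau=\sigma_T-A\nabla u_T$ on $K\in T$. Its interior moments are those of $B\nabla\varepsilon_T$, and its normal trace is controlled by (18) and (19). This gives $\|Z\|_K\lesssim\eta_T(K)$.

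Let $\zeta$ equal $(1-\Pi^p)(f-Lu_T)$ on $\mathcal R$ and zero elsewhere. On $\mathcal R$ we have
$$Z_0=(1-\Pi^p)Z_0=\zeta-\kappa(1-\Pi^p)\varepsilon_T .$$
The right side of (23) therefore equals $((0,\zeta),y')+\mathfrak g(x')$. Here $\mathfrak g\in X'$ is independent of $m$, and $\|\mathfrak g\|\lesssim\eta_T\lesssim1$.

By Lemma 8, the Galerkin solution in $X_{T_m}$ with datum $\zeta$ has first component $J\varepsilon$, where $\varepsilon\in N_{T_m}$ is the DPG residual for the right-hand side $\zeta$. The function $\zeta$ has zero mean on each element of $T$, and $\sum_{K\in T}h_K^2\|\zeta\|_K^2\lesssim\delta^2$ by (22). Using (13) on $T_m$ and Poincaré's inequality on $T$,
$$\|\varepsilon\|_V^2=(\zeta,\varepsilon)=(\zeta,\varepsilon-\mathcal E\varepsilon)+(\zeta,\mathcal E\varepsilon)\lesssim\delta\|\varepsilon\|_V .$$
So $\zeta$ contributes only $O(\delta)$ to $y_m-y_T$.

**Step 3: the remaining part stalls.** Let $x\in X_{\hat T}$ be the Galerkin solution with datum $\mathfrak g$. Then $\|x\|_X\lesssim1$. The corresponding solution in $X_{T_m}$ is $P_mx$, where $P_m$ is the Galerkin projection of $\mathfrak B$ onto $X_{T_m}$.

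By Lemma 8 and nestedness, these projections satisfy the hypotheses of Lemma 9. Hence the sum of $\|(P_{m+1}-P_m)x\|_X$ over the block is $O(n^\nu)$. Over one of its $n/W$ disjoint runs of $W$ consecutive steps, the sum is $O(Wn^{\nu-1})$.

Choose $n$ so that $Wn^{\nu-1}\le\delta$, and let $i$ be the first index of that run. Together with Step 2, this gives $|y_m-y_i|\lesssim\delta$ for $i\le m\le i+W$. ∎

Theorem 1 now follows from Proposition 4, Lemma 5 and Proposition 6.

## 8. Least squares: proof of Theorem 2

The map $\mathcal L:H_0^1(\Omega)\times H(\operatorname{div};\Omega)\to H$ is an isomorphism. Its inverse sends $(G,G_0)$ to $(z,A\nabla z-G)$, where $z$ solves (9). For a pair $(w,\tau)$ in its domain, put
$$e_{w,\tau}(K)^2=\min_{q\in P^{p+1}}\|w-q\|_{1,K}^2+\min_{\chi\in RT_p(K)}\|\tau-\chi\|_K^2+\|(1-\Pi^p)\operatorname{div}\tau\|_K^2 .$$
This function is superadditive.

For $d\in\{2,3\}$, [EGSV] constructs a projector $\mathcal P$ onto $RT_T$ with $\operatorname{div}\mathcal P\tau=\Pi^p\operatorname{div}\tau$ and
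$$\|\tau-\mathcal P\tau\|_K^2\lesssim\sum_{K'\in\omega_K}\Big(\min_{\chi\in RT_p(K')}\|\tau-\chi\|_{K'}^2+h_{K'}^2\|(1-\Pi^p)\operatorname{div}\tau\|_{K'}^2\Big).$$
The residual $y_T$ is orthogonal to $\mathcal L(S_T\times RT_T)$. Together with (11), this gives
$$|(y_T,\mathcal L(w,\tau))|=|(y_T,\mathcal L(w-\mathcal Iw,\tau-\mathcal P\tau))|\lesssim\sum_K\eta_T(K)\,e_{w,\tau}(\omega_K).\tag{24}$$

**(P1).** Take $e=e_{u,\sigma}$ with $\sigma=A\nabla u$. Then $e(T)$ is at most the error of $(u_T,\sigma_T)$ in $H^1\times H(\operatorname{div})$, which is $O(\eta_T)$. For $(w,\tau)=(u,\sigma)$, the left side of (24) is $\eta_T^2$.

**(P2).** For $i\le m$, orthogonality gives $|y_m-y_i|^2=\eta_i^2-\eta_m^2$. So $N=W\lceil\delta^{-2}\rceil$ suffices.

**(P3).** Let $\varphi=\Gamma=(G,G_0)$ have norm one, and let $(z,\tau)=\mathcal L^{-1}\Gamma$. Then $\tau=A\nabla z-G$ and $\operatorname{div}\tau=Lz-G_0$. The coefficients $\beta,\gamma$ are uniformly Lipschitz on each element. Therefore $e_{z,\tau}(K)\lesssim\alpha(K)$ for $K\in T'$. Apply (24) on $T'$, and conclude with Lemma 7 and (2) as in Section 7.3.

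Theorem 2 follows from Proposition 4, Lemma 5 and Proposition 6. ∎

## 9. The Galerkin method: proof of Theorem 3

**Part 1.** Put
$$e(K)^2=\min_{q\in P^{p+1}}\|\nabla(u-q)\|_K^2+h_K^2\|(1-\Pi^p)f\|_K^2 .$$
This function is superadditive. Reliability and efficiency of the residual estimator, Céa's lemma and (11) give $\eta_T\simeq e(T)$. Property (LC) is proved in [CKNS].

Property (C) is classical for small $\theta$ [CKNS]. For general $\theta<1$ we use the extended comparison lemma of Diening and Storn [DS], which they establish for this problem. It gives $\mu>0$ such that, whenever $T\le\hat T$ and $\eta_{\hat T}\le\mu\eta_T$, some set $\mathcal S\subset T$ satisfies $\eta_T(\mathcal S)\ge\theta\eta_T$ and $\#\mathcal S\lesssim\#\hat T-\#T$. This implies (C), and Proposition 6 gives (IO).

**Part 2.** Put
$$E(T)=\|\nabla(u-u_T)\|^2+\sum_{K\in T}h_K^2\|f\|_K^2,\qquad E_j=E(T_j),\qquad t_j=\max_K\eta_j(K).$$
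As in Part 1, $\eta_T^2\simeq E(T)\simeq e(T)^2$, now with
$$e(K)^2=\min_{q\in P^1}\|\nabla(u-q)\|_K^2+h_K^2\|f\|_K^2 .$$
The sequence $E_j$ is nonincreasing, and it tends to zero by [MSV]. Discrete efficiency and discrete reliability, in the form given in [Li], state that
$$\#M_j\,t_j^2\lesssim E_j-E_{j+1},\qquad E_j-E(\hat T)\lesssim(\#\hat T-\#T_j)\,t_j^2\quad(T_j\le\hat T).\tag{25}$$

Suppose that $E_\ell>0$ and $E(T^*)\le cE_\ell$. Let $I_i$ be the set of $j$ with $2^{-i-1}E_0<E_j\le2^{-i}E_0$. For an integer $N$, let $\nu_i$ be the sum of the numbers $n_j$ from Section 5 over $j\in I_i\cup\dots\cup I_{i+N-1}$.

For $j\in I_i$ with $j<\ell$, let $m$ be the first index with $E_m\le2^{-i-N}E_0$. By (8),
$$E(T_{j,m})\lesssim(c+2^{1-N})E_j,\qquad\#T_{j,m}-\#T_j\le\nu_i .$$
Fix $c$ small and $N$ large, so that $E(T_{j,m})\le E_j/2$. The second inequality of (25) gives $E_j\lesssim\nu_it_j^2$. The first then gives
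$$\#M_j\lesssim\nu_i\,\frac{E_j-E_{j+1}}{E_j}.$$
The fractions sum to at most $2$ over $j\in I_i$. By (1) and (8),
$$\#T_\ell-\#T_0\lesssim\sum_i\nu_i\le N(\#T^*-\#T_0).$$
This yields (IO), as at the end of the proof of Proposition 6. ∎
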